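\documentclass[10pt]{amsart}
\newcommand{\point}{\vspace{3mm}\par\refstepcounter{subsection}{\bf \thesubsection.} }
\newcommand{\tpoint}[1]{\vspace{3mm}\par\refstepcounter{subsection}{\bf \thesubsection.} {\em #1. ---} }
\newcommand{\epoint}[1]{\vspace{3mm}\par\refstepcounter{subsection}{\bf \thesubsection.} {\em #1.} }
\newcommand{\bpoint}[1]{\vspace{3mm}\par\refstepcounter{subsection}{\bf \thesubsection.} {\bf #1.} }
\newcommand{\epf}{\qed \vspace{+10pt}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cmbar}{\overline{\mathcal{M}}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}
\pagestyle{plain}
\title{Divisibility of tautological classes via Pad\'e approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tautological classes of degree at least $g$ vanish on the moduli space of smooth pointed curves of genus $g>0$. We show that those of degree greater than $2g/3$ are already divisible by every cotangent line class. This follows from a divisibility criterion for individual monomials, which reaches down to degree $g/2$ and is exact for squarefree monomials in the $\psi$-classes. In particular, the stable rational cohomology of the mapping class group restricts to zero in degrees above $4g/3$ on a surface of genus $g$ with boundary. The proof applies Gauss's continued fraction to the $3$-spin relations.
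\end{abstract}
\maketitle
\tableofcontents

{\parskip=12pt

\section{Introduction}

Graber and Vakil (\cite{gv1}) presented the formula of Ekedahl, Lando, Shapiro and Vainshtein as evidence that the tautological classes on the moduli space of curves are governed by combinatorics. The basic structural fact about these classes is a vanishing theorem: on $\cm_{g,n}$, with $g>0$, they are zero in degrees at least $g$. This is due to Looijenga (\cite{l}) and Ionel (\cite{i}), and in a stronger form to Graber and Vakil (\cite{gv2}). Degree $g-1$ is described in \cite{bsz}. Both results have since been derived from explicit families of relations (\cite{cgjz}, \cite{klls}).

Less is known in lower degrees. The Faber-Zagier relations are conjectured to be complete on $\cm_g$ (\cite{pp}). Pixton proved this in genus $25$, where it contradicts Faber's Gorenstein conjecture (\cite{p2}). Kong (\cite{k} Section 4.2) reports unverified machine proofs for $g\leq 40$ and in degrees less than $2g/5$. Pixton's argument led him to ask when $\kappa_m$ is divisible by a power of $\psi$ on $\cm_{g,1}$ (\cite{p2} Section 4). That question is the closest earlier work we know.

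Theorem \ref{main} is a divisibility criterion valid for all tautological monomials in all genera. It implies that trivializing one cotangent line lowers the vanishing bound from $g$ to $2g/3$, and to $g/2$ for some monomials (Sections \ref{mcg} and \ref{long}).

The geometric input is the $3$-spin relations, conjectured by Pixton (\cite{p1}) and proved by Pandharipande, Pixton and Zvonkine in cohomology (\cite{ppz}) and by Janda in the Chow ring (\cite{j}). The continued fraction we use is classical (see \cite{w}). The new observation is that its remainders combine the $3$-spin relations into monomial ones.

This falls short of the main problem. We do not prove that the known relations are complete, and our exponent is weaker than the one in Pixton's question. Section \ref{sharp} shows in what sense the constants $1/2$ and $2/3$ are best possible.

\section{Definitions and statement}

\point \label{notation}
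We work over $\mathbb{C}$, with rational coefficients, and assume $2g-2+n>0$. Let $R^*(\cmbar_{g,n})$ be the tautological subring of the Chow ring, and $R^*(\cm_{g,n})$ its restriction to the locus of smooth curves. A {\em boundary class} is a linear combination of classes $\xi_{\Gamma *}\gamma$, where $\Gamma$ is a stable graph with at least one edge, $\xi_\Gamma$ is the gluing map, and $\gamma$ is a monomial in the $\psi$- and $\kappa$-classes of the vertices.

For a partition $\mu=(\mu_1,\dots,\mu_m)$, possibly empty, let $\pi:\cmbar_{g,n+m}\rightarrow\cmbar_{g,n}$ be the forgetful map, and set
$$
\kappa(\mu)=\pi_*\left(\psi_{n+1}^{\mu_1+1}\cdots\psi_{n+m}^{\mu_m+1}\right).
$$
This is $\kappa_{\mu_1}\cdots\kappa_{\mu_m}$ plus products with fewer factors (\cite{ac}). Hence $R^*(\cm_{g,n})$ is spanned by the {\em monomials} $\kappa(\mu)\prod\psi_i^{k_i}$.

\tpoint{Theorem} \label{main}
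{\em Write $\{1,\dots,n\}=I\sqcup J$. Let $k_i$ ($i\in I$) and $l_j$ ($j\in J$) be non-negative integers, and let $\mu$ be a partition. Suppose
\begin{equation}\label{hyp}
\sum_{i\in I}\left\lceil\frac{3k_i}{2}\right\rceil+\sum_{s=1}^m\left\lceil\frac{3\mu_s}{2}\right\rceil\;\geq\; g+\sum_{j\in J}\left\lfloor\frac{3l_j}{2}\right\rfloor .
\end{equation}
Then there is a class $\alpha\in R^*(\cmbar_{g,n})$ such that
$$
\kappa(\mu)\prod_{i\in I}\psi_i^{k_i}\;-\;\alpha\prod_{j\in J}\psi_j^{l_j}
$$
is a boundary class. In particular, $\prod_{j\in J}\psi_j^{l_j}$ divides $\kappa(\mu)\prod_{i\in I}\psi_i^{k_i}$ in $R^*(\cm_{g,n})$.}

We call the left side of (\ref{hyp}) the {\em size} of the monomial. A monomial of degree $d$ has size $(3d+o)/2$, where $o$ is the number of odd integers among the $k_i$ and $\mu_s$.

\tpoint{Corollary} \label{cor}
{\em For $n\geq 1$, the ring $R^*(\cm_{g,n})/(\psi_n)$ is spanned by the monomials of size at most $g$ that do not involve $\psi_n$. It is zero in degrees greater than $2g/3$.}

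{\em Proof.} Take $J=\{n\}$ and $l_n=1$. Then (\ref{hyp}) says that the size is greater than $g$. This holds for every monomial of degree greater than $2g/3$. \epf

\epoint{Application: mapping class groups} \label{mcg}
Let $\Gamma_g^1$ be the mapping class group of a surface of genus $g\geq 1$ with one boundary component. Its rational cohomology is that of the space of non-zero cotangent vectors over $\cm_{g,1}$, on which $\psi_1$ vanishes. The stable cohomology is $\Q[\kappa_1,\kappa_2,\dots]$ (\cite{mw}), and the restriction map
$$
H^{2d}(\Gamma_\infty;\Q)\rightarrow H^{2d}(\Gamma_g^1;\Q)
$$
is an isomorphism for $3d\leq g-1$ (\cite{b}). By Corollary \ref{cor}, {\em it is zero for $3d>2g$}. So no stable class survives beyond about twice the stable range.

Equivalently, consider an oriented surface bundle of fiber genus $g$ with a section whose normal Euler class is torsion. Every polynomial in its Miller-Morita-Mumford classes of cohomological degree greater than $4g/3$ vanishes rationally. By Mumford's formula (\cite{m}), this includes all polynomials of such degree in the Hodge classes $\lambda_i$.

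\epoint{Application: degrees between $g/2$ and $2g/3$} \label{long}
(i) For $k\geq 1$ we have $\lceil 3k/2\rceil\geq k+1$. Suppose a monomial has degree $d$, and exactly $t$ of the $k_i$ and $\mu_s$ are non-zero. If $d+t>g$, then the monomial is divisible by every $\psi_j$.

(ii) In particular, if $2d>g$, then $\psi_1\cdots\psi_d$ is divisible by $\psi_{d+1}$ on $\cm_{g,d+1}$, and $\kappa(1^d)$ is divisible by $\psi_1$ on $\cm_{g,1}$. The first statement fails whenever $2d\leq g$ (Proposition \ref{exact}).

(iii) On $\cm_{g,1}$, the class $\kappa_m$ is divisible by $\psi^l$ if $\lfloor 3l/2\rfloor\leq\lceil 3m/2\rceil-g$. Pixton asks whether one may take $l=2m+1-g$, for $m+1\leq g\leq 2m$.

\section{Background: the $3$-spin relations}

\point \label{spin}
Following \cite{ppz}, set
\begin{align*}
B_0(T)&=\sum_{r\geq 0}\frac{(6r)!}{(2r)!(3r)!}(-T)^r=1-60T+\cdots,\\
B_1(T)&=\sum_{r\geq 0}\frac{1+6r}{1-6r}\,\frac{(6r)!}{(2r)!(3r)!}(-T)^r=1+84T+\cdots.
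\end{align*}
Write $\log B_0(T)=\sum_{r\geq 1}\beta_rT^r$. For $\zeta=\pm1$, let
$$
K_\zeta=\exp\Big(-\sum_{r\geq 1}\beta_r\zeta^r\kappa_r\Big).
$$
We write $[\,\cdot\,]_d$ for the part of degree $d$.

We use the following form of the $3$-spin relations (\cite{ppz} Theorem 1 in cohomology, \cite{j} in the Chow ring). {\em If $a_1,\dots,a_N\in\{0,1\}$ and $3d\geq g+\sum a_i$, then
\begin{equation}\label{ppz}
\sum_{\zeta=\pm1}\zeta^{g-1}\Big[K_\zeta\prod_{i=1}^N\zeta^{a_i}B_{a_i}(\zeta\psi_i)\Big]_d
\end{equation}
is a boundary class on $\cmbar_{g,N}$.} The published relation is a sum over stable graphs, and (\ref{ppz}) is twice the term of the graph with no edges. All we need about $K_\zeta$ is that it is tautological with constant term $1$.

\epoint{Insertions and their weights} \label{insertions}
Let $V=\Q[T]e_0\oplus\Q[T]e_1$. Give $T^be_a$ the {\em weight} $3b+a$, and let $\wt(v)$ be the largest weight of a term of $v\in V$. To $v=P(T)e_0+Q(T)e_1$ attach the two power series
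$$
v_\zeta(T)=P(T)B_0(\zeta T)+\zeta\,Q(T)B_1(\zeta T),\qquad \zeta=\pm1,
$$
written $v_+$ and $v_-$. The maps $v\mapsto v_\pm$ are $\Q[T]$-linear.

The {\em conjugate} of $v$ is $v^*=P(-T)e_0-Q(-T)e_1$. It has the same weight as $v$, and
\begin{equation}\label{conj}
(v^*)_\zeta(T)=v_{-\zeta}(-T).
\end{equation}

\tpoint{Lemma} \label{weighted}
{\em If $v_1,\dots,v_N\in V$ and $3d\geq g+\sum\wt(v_i)$, then
$$
\Big[K_{+1}\prod_i (v_i)_+(\psi_i)\Big]_d+(-1)^{g-1}\Big[K_{-1}\prod_i (v_i)_-(\psi_i)\Big]_d
$$
is a boundary class on $\cmbar_{g,N}$.}

{\em Proof.} By multilinearity we may assume $v_i=T^{b_i}e_{a_i}$. The hypothesis then reads $3(d-\sum b_i)\geq g+\sum a_i$. Take (\ref{ppz}) in degree $d-\sum b_i$ and multiply it by $\prod\psi_i^{b_i}$. By the projection formula, the result is again a boundary class. \epf

The next lemma is standard. It will let us deduce the statement about $\kappa$-classes from the one about $\psi$-classes.

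\tpoint{Lemma} \label{push}
{\em Let $\pi:\cmbar_{g,n+m}\rightarrow\cmbar_{g,n}$ be the forgetful map, and $\Pi=\psi_{n+1}\cdots\psi_{n+m}$.

(a) For $i\leq n$, we have $\Pi\,\psi_i=\Pi\,\pi^*\psi_i$.

(b) If $\delta$ is a boundary class, then so is $\pi_*(\Pi\,\delta)$.}

{\em Proof.} Consider a stable graph with at least one edge. Suppose one of its vertices becomes unstable when the last $m$ markings are forgotten. That vertex has genus $0$, carries $t\geq 1$ of those markings, and has at most two other half-edges. Its moduli space has dimension at most $t-1$, while $\Pi$ contributes $t$ cotangent line classes to it. Hence $\Pi$ pulls back to zero on the stratum.

The difference $\psi_i-\pi^*\psi_i$ is a sum of divisors of this kind, which gives (a).

For (b), only graphs whose vertices all remain stable contribute. For such a graph, $\pi\circ\xi_\Gamma$ is a product of forgetful maps followed by the gluing map of a graph with the same edges. Forgetful maps push polynomials in $\psi$- and $\kappa$-classes forward to polynomials of the same kind (\cite{ac}). \epf

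\section{Pad\'e approximation}

\bpoint{Hypergeometric preliminaries}
We look for insertions $v$ of small weight such that $v_+$ vanishes to high order. Put $z=-432\,T$, and define the formal series
$$
F(a,b)=\sum_{r\geq 0}\frac{(a)_r(b)_r}{r!}\,z^r,\qquad (a)_r=a(a+1)\cdots(a+r-1).
$$
Comparing ratios of consecutive coefficients gives
$$
B_0=F(\tfrac16,\tfrac56),\qquad B_1=F(\tfrac76,-\tfrac16).
$$
Since $(a+1)_r-(a)_r=r\,(a+1)_{r-1}$, we have the contiguous relations
\begin{equation}\label{contig}
\begin{aligned}
F(a+1,b)-F(a,b)&=bz\,F(a+1,b+1),\\
F(a,b+1)-F(a,b)&=az\,F(a+1,b+1).
\end{aligned}
\end{equation}
Take $(a,b)=(\frac16,-\frac16)$ and subtract the first relation from the second:
\begin{equation}\label{first}
B_0-B_1=\tfrac13\,z\,F(\tfrac76,\tfrac56).
\end{equation}

For $j\geq 0$, set
\begin{align*}
f_{2j}&=F(j+\tfrac16,\,j+\tfrac56), & c_{2j}&=j+\tfrac56,\\
f_{2j+1}&=F(j+\tfrac76,\,j+\tfrac56), & c_{2j+1}&=j+\tfrac76 .
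\end{align*}
The two relations (\ref{contig}), used for even and odd $k$ respectively, give
\begin{equation}\label{gauss}
f_{k+1}-f_k=c_k\,z\,f_{k+2}\qquad(k\geq 0).
\end{equation}
This is the recursion behind Gauss's continued fraction for $f_1/f_0$. We copy it in $V$, defining
\begin{equation}\label{rec}
u_0=e_0,\qquad u_1=3(e_0-e_1),\qquad u_{k+2}=\frac{u_{k+1}-z\,u_k}{c_k}.
\end{equation}

\tpoint{Lemma} \label{pade}
{\em For all $k\geq 0$:

(a) $\wt(u_k)\leq\lfloor 3k/2\rfloor$;

(b) $(u_k)_+=z^kf_k=(-432)^kT^k+O(T^{k+1})$;

(c) $(u_k)_-(0)\neq 0$.}

{\em Proof.} Part (a) is clear for $k=0,1$. By (\ref{rec}),
$$
\wt(u_{k+2})\leq\max\big(\wt(u_{k+1}),\,\wt(u_k)+3\big),
$$
and (a) follows by induction.

Part (b) holds for $k=0$ by definition, and for $k=1$ by (\ref{first}). Multiplying (\ref{gauss}) by $z^{k+1}$ shows that the series $z^kf_k$ satisfy the recursion in (\ref{rec}).

For (c), the values for $k=0$ and $k=1$ are $1$ and $6$. Setting $T=0$ in (\ref{rec}) gives $(u_{k+2})_-(0)=(u_{k+1})_-(0)/c_k$, and every $c_k$ is positive. \epf

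By (\ref{conj}), the roles of the two series are exchanged for $u_l^*$. Thus $(u_l^*)_-$ is divisible by $T^l$, and $(u_l^*)_+$ has non-zero constant term.

\bpoint{Proof of Theorem \ref{main}}
Suppose first that $\mu$ is empty, and let $d=\sum_{i\in I}k_i$. Insert $v_i=u_{k_i}$ at each $i\in I$, and $v_j=u_{l_j}^*$ at each $j\in J$. Since $3k=\lceil 3k/2\rceil+\lfloor 3k/2\rfloor$, hypothesis (\ref{hyp}) is equivalent to
$$
3d\geq g+\sum_{i\in I}\lfloor 3k_i/2\rfloor+\sum_{j\in J}\lfloor 3l_j/2\rfloor .
$$
By Lemma \ref{pade}(a), Lemma \ref{weighted} applies in degree $d$. We examine its two terms.

In the first term, the factor at $i\in I$ begins with a non-zero multiple of $\psi_i^{k_i}$. These leading terms already have total degree $d$. So only the constant terms of $K_{+1}$ and of the factors at $j\in J$ contribute, and those are non-zero. The first term is therefore $c\prod_{i\in I}\psi_i^{k_i}$, where
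$$
c=(-432)^d\prod_{j\in J}(u_{l_j})_-(0)\neq 0 .
$$

In the second term, the factor at each $j\in J$ is divisible by $\psi_j^{l_j}$. So the second term is $\prod_{j\in J}\psi_j^{l_j}$ times a polynomial in $\psi$- and $\kappa$-classes. Dividing by $c$ proves the theorem in this case.

Now let $\mu=(\mu_1,\dots,\mu_m)$ be arbitrary. Work on $\cmbar_{g,n+m}$, and add the last $m$ markings to $I$, with exponents $\mu_1,\dots,\mu_m$. Hypothesis (\ref{hyp}) is unchanged. By the case just proved,
$$
\prod_{i\in I}\psi_i^{k_i}\prod_{s=1}^m\psi_{n+s}^{\mu_s}-\alpha'\prod_{j\in J}\psi_j^{l_j}=\delta
$$
for a tautological class $\alpha'$ and a boundary class $\delta$. Multiply by $\Pi$ and push forward. Lemma \ref{push}(a) and the projection formula give
$$
\kappa(\mu)\prod_{i\in I}\psi_i^{k_i}-\pi_*(\Pi\,\alpha')\prod_{j\in J}\psi_j^{l_j}=\pi_*(\Pi\,\delta).
$$
The right side is a boundary class by Lemma \ref{push}(b). \epf

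\section{A case for the constants $1/2$ and $2/3$}
\label{sharp}

For squarefree monomials the criterion is exact, even in cohomology and with arbitrary cofactors.

\tpoint{Proposition} \label{exact}
{\em Let $g,d\geq 1$. The following are equivalent:

(a) $\psi_{d+1}$ divides $\psi_1\cdots\psi_d$ in $R^*(\cm_{g,d+1})$;

(b) $\psi_{d+1}$ divides $\psi_1\cdots\psi_d$ in $H^*(\cm_{g,d+1};\Q)$;

(c) $2d>g$.}

{\em Proof.} Theorem \ref{main} shows that (c) implies (a), and (a) clearly implies (b).

Let $\Gamma^1_{g,d}$ be the pure mapping class group of a genus $g$ surface with one boundary component and $d$ marked points. Its rational cohomology is that of the space of non-zero cotangent vectors at the last marking over $\cm_{g,d+1}$. So it suffices to show that $\psi_1\cdots\psi_d\neq 0$ in $H^{2d}(\Gamma^1_{g,d};\Q)$ when $g\geq 2d$.

First take $g=2$ and $d=1$. The space $\cm_{2,2}$ is the complement of the diagonal $\Delta$ in the fiber square of the universal curve over $\cm_2$. Hence the kernel of restriction on $H^2$ is spanned by $\Delta$. On a fiber $C\times C$, the diagonal and the pullbacks of $K_C$ from the two factors are linearly independent. So $\psi_1$ and $\psi_2$ are independent in $H^2(\cm_{2,2};\Q)$. By the Gysin sequence, $\psi_1\neq 0$ in $H^2(\Gamma^1_{2,1};\Q)$.

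If $g\geq 2d$, choose $d$ disjoint subsurfaces of genus $2$, each with one boundary component and one marked point. Extension by the identity gives a homomorphism
$$
(\Gamma^1_{2,1})^d\rightarrow\Gamma^1_{g,d}.
$$
It pulls $\psi_i$ back to the class $\psi_1$ of the $i$th factor. By the K\"unneth formula, the pullback of $\psi_1\cdots\psi_d$ is non-zero. \epf

At the other end of the range, the constant $2/3$ cannot be lowered using the known relations. Let $P^d_g$ be the degree $d$ part of $\Q[\psi,\kappa_1,\kappa_2,\dots]$ modulo $\psi$ and the restrictions to $\cm_{g,1}$ of all of Pixton's relations. Let $p(d)$ be the number of partitions of $d$.

\tpoint{Proposition} \label{count}
{\em Fix $\epsilon>0$. As $g\rightarrow\infty$, we have $\dim P^d_g=(1-o(1))\,p(d)$, uniformly for $d\leq(2/3-\epsilon)g$.}

{\em Proof.} Put $w=3d-g$. The relations of degree $d$ on $\cm_{g,1}$ are spanned by a list indexed by pairs $(a,\sigma)$ with $a+|\sigma|<w$. Here $a\geq 0$ is an integer and $\sigma$ is a partition with no part congruent to $2$ modulo $3$ (\cite{p1}; \cite{ppz} Section 3.5). There are none if $w\leq 0$, so assume $d>g/3$.

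For any $t>0$, the number of such pairs is at most
$$
w\,e^{tw}\prod_{\substack{r\geq 1\\ r\not\equiv 2\bmod 3}}(1-e^{-tr})^{-1}.
$$
As $t\rightarrow 0$, the logarithm of the product is $\pi^2/(9t)+O(\log(1/t))$. Taking $t=\pi/(3\sqrt{w})$ bounds the number of relations by
$$
\exp\left(\tfrac{2\pi}{3}\sqrt{w}+O(\log g)\right).
$$
The hypothesis gives $w\leq(3/2-\epsilon')d$, for some $\epsilon'>0$ depending only on $\epsilon$. On the other hand, there are $p(d)$ monomials of degree $d$ in the $\kappa_i$, and by the Hardy-Ramanujan formula
$$
p(d)=\exp\left(\tfrac{2\pi}{3}\sqrt{3d/2}+O(\log d)\right).
$$
So the number of relations is $o(p(d))$. \epf

Thus replacing $2/3$ by a smaller constant in Corollary \ref{cor} would disprove the completeness of Pixton's relations on $\cm_{g,1}$ for all large $g$. We do not expect Theorem \ref{main} to be exact for every monomial. For instance, the computations in \cite{p2} suggest that $\psi$ divides $\kappa_m$ as soon as $2m\geq g$, and our method does not show this.

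}

\end{document}
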